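\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Kt}{\mathrm{K}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\supp}{\mathrm{supp}}
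\newcommand{\omax}{\otimes_{\max}}

\title[Equivariant *-homomorphisms and finite cyclic subgroups]
{Equivariant *-homomorphisms, reduction to finite cyclic subgroups and equivariant absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider actions of a countable exact group on unital separable C*-algebras, subject to a weak Rokhlin-type condition. We show that an equivariant *-homomorphism is approximately unitarily equivalent to a cocycle conjugacy if and only if this is so over every finite cyclic subgroup. The algebras need not be simple or nuclear. Every action of an amenable group satisfies the condition after tensoring with the Bernoulli shift on the Jiang-Su algebra. As applications, absorption and classification of strongly self-absorbing actions are reduced to finite cyclic subgroups.
\end{abstract}

\maketitle
\tableofcontents

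\section{Introduction}

A basic question in the classification of group actions is how much of the problem is already decided by the underlying algebras. For von Neumann algebras there is a very general answer. Following work of Connes and Jones, Ocneanu showed in \cite{Oc} that centrally free, pointwise approximately inner actions of a countable amenable group on a McDuff factor are unique up to cocycle conjugacy. The factor does not have to be injective.

For C*-algebras, generality of the algebra has usually been obtained at the expense of generality of the group. Izumi \cite{Iz} proved that Rokhlin actions of a finite group on a unital separable C*-algebra are conjugate when they are pointwise approximately unitarily equivalent. After work of Nawata \cite{Naw}, Gardella and Santiago \cite{GS} extended this to all separable C*-algebras, classified the equivariant *-homomorphisms, and deduced an equivariant UHF-absorption theorem. The Rokhlin property is restrictive, however: no action of a nontrivial finite group on the Jiang-Su algebra $\JS$ has it. Actions of arbitrary countable amenable groups have been classified by Gabe and Szab\'o \cite{GaSz} on Kirchberg algebras, by Pagliero and Szab\'o \cite{PS} on nuclear C*-algebras under equivariant $\mathcal O_2$-stability, and very recently by Gardella \cite{Gar} on unital, stably finite, classifiable C*-algebras, in each case under an outerness assumption. These theorems require nuclearity, and the last one also requires simplicity.

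In this paper we prove a theorem that applies to all countable exact groups and all separable C*-algebras. The Rokhlin property is replaced by a condition on central sequences which we call the Bernoulli property. If the group is amenable, then any action acquires this property after tensoring with the Bernoulli shift on $\JS$, an operation that does not change a $\JS$-stable algebra. The main result, Theorem \ref{thm: main}, is the following.
\begin{quote}
\emph{A unital equivariant *-homomorphism between unital separable C*-dynamical systems with the Bernoulli property is approximately unitarily equivalent to a cocycle conjugacy if and only if it is so over every finite cyclic subgroup.}
\end{quote}
For a torsion-free group, the condition only says that the map is approximately unitarily equivalent to an isomorphism of C*-algebras. Thus any invariant that classifies the underlying *-homomorphisms also detects cocycle conjugacies. The theorem can be regarded as a form of the strong Baum-Connes conjecture in which $\KK$-equivalence is replaced by isomorphism. It takes an equivariant map as input, and does not provide an invariant from which such maps can be constructed. Some input of this kind is needed, since Izumi's pointwise criterion fails already for $\Z^2$ (Remark \ref{rem: sharp}). In absorption problems the map is given, and the theorem reduces these problems completely to finite cyclic subgroups.

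The closest earlier result is \cite[Theorem 5.9]{Gar}, which produces a cocycle conjugacy between strongly outer amenable actions on simple, nuclear, stably finite, $\JS$-stable C*-algebras from a cocycle morphism that is invertible in $\KK^G$ and on traces. It is combined there with the work of Higson and Kasparov \cite{HK} and of Meyer and Nest \cite{MN} to settle the finite case of a conjecture of Szab\'o \cite{Sz2}. Our theorem gives another proof of that conjecture, and an extension to groups with torsion. For general separable C*-algebras, absorption theorems were obtained in \cite{GL} and \cite{Sz3} assuming finite Rokhlin dimension with commuting towers.

The proof divides the problem into a large part, where one can average over a Rokhlin tower, and a tracially small remainder, where there is enough room for K-theory to apply. This division goes back to Schafhauser \cite{Sch}. It is used for actions in \cite{Gar}, as are orthogonal translates in the Bernoulli shift. The difference here is that we apply K-theory to relative commutants rather than to the given algebras. Only a single projection has to be lifted, so no absorption theorem for extensions is needed, and nuclearity plays no role.

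The paper has the following structure. Section 2 contains the definitions, examples of the Bernoulli property, and the results from $\KK$-theory that we use. In Section 3 we study the K-theory of certain inclusions and construct approximately invariant vectors, which take the place of Rokhlin projections.

In Section 4 we prove uniqueness and existence results for equivariant *-homomorphisms, deduce the main theorem and a nonunital version of it, and apply them to inductive limits of 1-dimensional NCCW-complexes. Section 5 deals with absorption.

\section{Preliminary definitions and results}

Throughout, $G$ is a countable discrete group. A \emph{$G$-algebra} is a C*-algebra with an action of $G$. We write $g\cdot x$ for the action, and for the actions it induces on multiplier algebras, ultrapowers, tensor products and Hilbert modules. The unitization of $A$ is $\widetilde A$. The symbols $\odot$ and $\otimes$ stand for the algebraic and the minimal tensor product, and $\precsim$ stands for Cuntz subequivalence.

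We put $\K=\K(\ell^2(G))$, with the action induced by left translation, and identify $c_0(G)$ with its diagonal. We put $\HH=\ell^2(G\times\N)$, with $G$ acting on the first coordinate. If $E$ is a unital C*-algebra, then elements $\xi$ of a Hilbert module such as $E\otimes\HH$ are treated as columns, and $\xi$ is a \emph{unit vector} if $\xi^*\xi=1$.

\subsection{Ultrapowers and equivalences}
Fix a free ultrafilter $\omega$ on $\N$, and let $C_\omega$ denote the norm ultrapower of $C$. The following are standard consequences of Kirchberg's $\varepsilon$-test \cite[Lemma A.1]{Kir}.

\begin{lemma}\label{lem: saturation}
Let $C$ be a unital separable $G$-algebra.
\begin{itemize}
\item[(i)] Consider countably many conditions of the form $\|P\|=r$, where $P$ is a *-polynomial with coefficients in $C_\omega$ in countably many bounded unknowns and their translates. If every finite set of these conditions can be satisfied to any precision in $C_\omega$, or in $(C_\omega)_\omega$, then all of them can be satisfied simultaneously in $C_\omega$.
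\item[(ii)] Suppose that a separable unital $G$-algebra $D$ has a unital equivariant *-homomorphism into $C_\omega\cap C'$. Then it has one into $C_\omega$ whose range commutes with any prescribed separable subset.
\end{itemize}
\end{lemma}

Let $A$ and $B$ be unital separable $G$-algebras. As in \cite{Sz4}, a (unital) \emph{cocycle morphism} $(\phi,u)\colon A\to B$ consists of a unital *-homomorphism $\phi$ and unitaries $u_g\in B$ such that $u_{gf}=u_g(g\cdot u_f)$ and $\phi(g\cdot a)=u_g(g\cdot\phi(a))u_g^*$. It is a \emph{cocycle conjugacy} if $\phi$ is an isomorphism. For cocycle conjugacies of nonunital algebras, the $u_g$ are taken in the multiplier algebra. We write $\alpha\simeq\beta$ if the actions $\alpha$ and $\beta$ are cocycle conjugate.

\begin{definition}
Let $H$ be a subgroup of $G$. We call $(\phi,u)$ an \emph{$H$-equivalence} if it is approximately unitarily equivalent to a cocycle conjugacy over $H$. That is, there are unitaries $w_n\in B$ such that $\Ad(w_n)\circ\phi$ converges pointwise to an isomorphism and $w_nu_g(g\cdot w_n^*)$ converges for every $g\in H$. We call $(\phi,u)$ a \emph{local equivalence} if it is an $H$-equivalence for every finite cyclic subgroup $H$, including the trivial one.
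\end{definition}

No compatibility between different subgroups is required. An $H$-equivalence is injective. After perturbing the action on $B$ by $u$, it therefore becomes the inclusion of an invariant unital subalgebra, with the trivial cocycle.

\begin{lemma}\label{lem: criterion}
A unital inclusion $A\subseteq B$ of separable $G$-algebras is an $H$-equivalence if and only if, for all finite sets $F\subseteq A$, $F'\subseteq B$, $S\subseteq H$ and all $\varepsilon>0$, there is a unitary $z\in B$ such that
\[
\|za-az\|<\varepsilon,\qquad \dist(zbz^*,A)<\varepsilon,\qquad \|s\cdot z-z\|<\varepsilon
\]
for $a\in F$, $b\in F'$ and $s\in S$.
\end{lemma}
\begin{proof}
Suppose that the unitaries $w_n$ are as in the definition, and let $\theta$ be the limit isomorphism. For large $n$ and all $l\geq n$, the unitary $z=w_l^*w_n$ satisfies the first and third inequalities. For fixed $n$, the element $zbz^*$ tends to $\theta^{-1}(w_nbw_n^*)\in A$ as $l\to\infty$.

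The converse is the one-sided intertwining argument of \cite[Lemma 2.1]{Sz1}, which we recall. Take dense sequences $(a_j)$ in $A$ and $(b_j)$ in $B$, and enumerate $H$. Choose unitaries $z_n$ and elements $a_{j,n}\in A$ inductively, with $w_n=(z_n\cdots z_1)^*$, so that the following hold up to $2^{-n}$: the element $w_n^*b_jw_n$ equals $a_{j,n}$ for $j\leq n$; the unitary $z_n$ commutes with $a_j$ for $j\le n$ and with $a_{j,l}$ for $j\leq l<n$; and $z_n$ is fixed by the first $n$ elements of $H$. Then $(w_n)$ is as required.
\end{proof}

\subsection{The Bernoulli property}
A compact metrizable $G$-space $Y$ is \emph{amenable} if for all finite $S\subseteq G$ and $\varepsilon>0$ there is a continuous map $y\mapsto\nu_y$, from $Y$ to the probability measures on some finite subset of $G$, with $\|\nu_{sy}-s\nu_y\|_1<\varepsilon$ for $s\in S$ and $y\in Y$. Such a space exists precisely when $G$ is exact, and it can be taken to be a point when $G$ is amenable; see \cite{BO}.

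Give $[0,1]^G$ the action $(gx)_f=x_{g^{-1}f}$ and the product Lebesgue measure $m$. For a positive element $a\in C(Y\times[0,1]^G,\M_n)$ and $y\in Y$, put
\[
d_y(a)=\int \mathrm{rank}\, a(y,x)\,dm(x).
\]

\begin{definition}\label{df: Bernoulli}
A separable unital $G$-algebra $D$ is a \emph{Bernoulli algebra} if there are an amenable $G$-space $Y$ and a unital equivariant *-homomorphism $\pi\colon C(Y\times[0,1]^G)\to D$ such that $\pi(C(Y))$ is central and
\begin{equation}\label{eq: comparison}
\sup_{y\in Y}d_y(a)<\inf_{y\in Y}d_y(b)\quad\Longrightarrow\quad\pi(a)\precsim\pi(b)
\end{equation}
for all positive matrix-valued functions $a$ and $b$. An action on a unital separable C*-algebra $A$ has the \emph{Bernoulli property} if some Bernoulli algebra has a unital equivariant *-homomorphism into $A_\omega\cap A'$.
\end{definition}

The property is invariant under cocycle conjugacy, and passes to tensor products with arbitrary actions on unital separable C*-algebras. It is enough to test \eqref{eq: comparison} on countably many pairs. Hence, if it holds in a nonseparable algebra, then it holds in a separable invariant subalgebra.

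\begin{example}\label{eg: model}
Let $G$ be exact, let $Y$ be an amenable $G$-space, and let $D=C(Y)\otimes\JS^{\otimes G}$, where $G$ shifts the copies of $\JS$. There is a positive contraction in $\JS$ with Lebesgue spectral distribution \cite[Theorem 2.1]{Ror}, and its translates define $\pi$. Condition \eqref{eq: comparison} holds because $D$ is nuclear and has almost unperforated Cuntz semigroup \cite[Proposition 3.2 and Theorem 4.5]{Ror}. So $D$ is a Bernoulli algebra.

We denote by $\delta^G$ the diagonal action on $\DD=D^{\otimes\N}$, and call it the \emph{model action}. It has the Bernoulli property, and hence so does $\alpha\otimes\delta^G$ for every action $\alpha$ on a unital separable C*-algebra. If $G$ is amenable we take $Y$ to be a point. Since $\JS^{\otimes\N}\cong\JS$, the model action is then the Bernoulli shift on $\JS^{\otimes G}\cong\JS$.
\end{example}

The next proposition is not used in the proof of the main theorem. Recall that an action is \emph{strongly outer} if each $g\neq 1$ acts by an outer automorphism that remains outer on the weak closure associated with every trace fixed by $g$.

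\begin{proposition}\label{prop: automatic}
Let $G$ be amenable. The following actions have the Bernoulli property:
\begin{itemize}
\item[(i)] strongly outer actions on unital, simple, separable, nuclear, stably finite, $\JS$-stable C*-algebras;
\item[(ii)] pointwise outer actions on unital Kirchberg algebras.
\end{itemize}
\end{proposition}
\begin{proof}
Let $A$ be the algebra, and put $F=A_\omega\cap A'$.

(i) These actions absorb $\delta^G$ by \cite[Corollary B]{Gar}. When the trace is unique there is also a direct argument. Let $\mathcal R$ be the weak closure of $A$. By Ocneanu's theorem, $\mathcal R^\omega\cap\mathcal R'$ contains a positive contraction whose translates commute and have joint distribution $m$. The map $F\to\mathcal R^\omega\cap\mathcal R'$ is onto and its kernel is a $G$-$\sigma$-ideal (see \cite[Proposition 1.8]{Sz2} and \cite[Proposition 2.4]{Gar}). Thus, if $a\in F$ is a positive contractive lift, the kernel contains an invariant positive contraction $e$ that commutes with the translates of $a$ and is a unit for their commutators. The translates of $(1-e)a$ commute, and define $\pi$. Condition \eqref{eq: comparison} holds since $F$ has a unique trace and strict comparison \cite[Chapter 4]{BBSTWW}.

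(ii) The algebra $F$ is simple and purely infinite \cite{KP}. The action on it is pointwise outer, so it has nonzero projections with any prescribed finite family of translates pairwise orthogonal \cite{Nak}. Let $S\subseteq G$ be finite and let $x^1,\ldots,x^n\in[0,1]^G$. Take such a projection for $SS^{-1}$, write it as a sum of nonzero projections $e_1,\ldots,e_n$, and put $a=\sum_{i}\sum_{g\in S}x^i_g\,(g^{-1}\cdot e_i)$. The elements $g\cdot a$, for $g\in S$, commute and satisfy $(g\cdot a)e_i=x^i_ge_i$. By Lemma \ref{lem: saturation} (i), $F$ contains a positive contraction whose translates commute and have joint spectrum $[0,1]^G$. The resulting map $\pi$ is injective, so \eqref{eq: comparison} follows from pure infiniteness.
\end{proof}

\subsection{Equivariant KK-theory}
We use the triangulated category $\KK^G$ of separable $G$-algebras as in \cite{MN}. Mapping cones give exact triangles, and countable direct sums are coproducts. We need three known theorems.

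\begin{theorem}[{Higson \cite[Theorem 3.2.2]{Hig}}]\label{thm: Higson}
A split exact and stable functor from C*-algebras to abelian groups is homotopy invariant.
\end{theorem}

\begin{theorem}[{Thomsen; see \cite[Theorem 6.6]{Mey}}]\label{thm: universal}
Consider a split exact, homotopy invariant functor from separable $G$-algebras to abelian groups. Suppose that it inverts the inclusion $N\otimes\K(\HH_1)\to N\otimes\K(\HH_2)$ for every $N$ and all nonzero separable $G$-Hilbert spaces $\HH_1\subseteq\HH_2$. Then it factors through $\KK^G$.
\end{theorem}

\begin{theorem}\label{thm: BC}
Let $Y$ be an amenable $G$-space, and let $f$ be a morphism in $\KK^G$ that is invertible in $\KK^H$ for every finite cyclic subgroup $H$. Then $\id_{C(Y)}\otimes f$ is invertible in $\KK^G$.
\end{theorem}

Indeed, $f$ is invertible over all finite subgroups by a theorem of Arano and Kubota \cite{AK}; apply \cite[Theorem 3.1]{MNa} to the cone of $f$. So $\id_{C(Y)}\otimes f$ is a weak equivalence in $\KK^{G\ltimes Y}$. It is then invertible by the theorem of Higson, Kasparov and Tu \cite{HK,Tu}, in the form given in \cite[Theorem 8.5]{MN}.

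\section{K-theory and approximately invariant vectors}

The aim of this section is Theorem \ref{thm: vector}. To explain it, suppose that $G$ is finite and that $(e_g)_{g\in G}$ are Rokhlin projections. The column $\xi=(e_g)_{g}$ is an invariant unit vector, and the matrix $\xi\xi^*$ is diagonal. Compressing a diagonal *-homomorphism by $\xi$ is the averaging procedure of \cite{Iz} and \cite{GS}. In general $\xi\xi^*$ cannot be made diagonal. We show that it can be moved into any subalgebra that contains the diagonal and is large in the following sense.

\begin{definition}
An inclusion of $G$-algebras $N\subseteq\widehat N$ is \emph{locally inner} if, for every finite cyclic subgroup $H$ and all separable subsets $N_0\subseteq N$ and $\widehat N_0\subseteq\widehat N$, there is an $H$-invariant unitary multiplier $z$ of $\widehat N$ that commutes with $N_0$ and satisfies $z\widehat N_0z^*\subseteq N$.
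\end{definition}

\subsection{K-theory of locally inner inclusions}
For a $G$-algebra $N$, we consider the fixed point algebra
\[
\Omega(N)=\big((N\otimes\K(\HH))_\omega\big)^G.
\]

\begin{lemma}\label{lem: functor}
On separable $G$-algebras, the functor $\Kt_*(\Omega(\,\cdot\,))$ factors through $\KK^G$.
\end{lemma}
\begin{proof}
The functor is split exact, because $\Omega$ sends equivariantly split extensions to split extensions. Let $\HH_1\subseteq\HH_2$ be nonzero separable $G$-Hilbert spaces. By Fell's absorption principle, there is an equivariant unitary $w\colon\HH_2\otimes\HH\to\HH_1\otimes\HH$. The inclusion $\Omega(N\otimes\K(\HH_1))\to\Omega(N\otimes\K(\HH_2))$, followed by the isomorphism $\Ad(w)$, is conjugation by an isometric multiplier. So the inclusion is an isomorphism on K-theory. Homotopy invariance follows from Theorem \ref{thm: Higson}, applied to $E\mapsto\Kt_*(\Omega(N\otimes E))$ with the trivial action on $E$. Now use Theorem \ref{thm: universal}.
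\end{proof}

\begin{proposition}\label{prop: K-iso}
Let $J\subseteq\widehat J$ be locally inner. Suppose that, for some amenable $G$-space $Y$, the algebra $C(Y)$ acts unitally and equivariantly on $\widehat J$ by central multipliers that preserve $J$. Then $\Kt_*(\Omega(J))\to\Kt_*(\Omega(\widehat J))$ is an isomorphism.
\end{proposition}
\begin{proof}
All subalgebras in this proof are separable, $G$-invariant and closed under multiplication by $C(Y)$. Start with any subalgebras $J_0\subseteq J$ and $\widehat J_0\subseteq\widehat J$ such that $J_0\subseteq\widehat J_0$. There are only countably many finite cyclic subgroups. We can therefore choose increasing sequences $J_n\subseteq J$ and $\widehat J_n\subseteq\widehat J$, with $J_n\subseteq\widehat J_n$, with the following property. For all $n$ and every finite cyclic $H$, some $H$-invariant unitary multiplier $z$ of $\widehat J_{n+1}$ commutes with $J_n$ and satisfies $z\widehat J_nz^*\subseteq J_{n+1}$. In $\KK^H$, the map $\Ad(z)\colon\widehat J_n\to J_{n+1}$ shows that
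\begin{itemize}
\item[(a)] $J_n\to J_{n+1}$ factors through $J_n\to\widehat J_n$;
\item[(b)] $\widehat J_n\to\widehat J_{n+1}$ factors through $J_{n+1}\to\widehat J_{n+1}$.
\end{itemize}

Let $J_\infty$ and $\widehat J_\infty$ be the closures of the unions. For $n\leq\infty$, let $M_n$ be the mapping cone of $J_n\to\widehat J_n$. We have compatible exact triangles
\[
\Sigma\widehat J_n\to M_n\to J_n\to\widehat J_n .
\]
By (a), the composition $M_n\to M_{n+1}\to J_{n+1}$ is zero in $\KK^H$. Hence $M_n\to M_{n+1}$ factors through $\Sigma\widehat J_{n+1}\to M_{n+1}$. By (b), the composition $\Sigma\widehat J_{n+1}\to M_{n+1}\to M_{n+2}$ is zero in $\KK^H$. Therefore $M_n\to M_{n+2}$ is zero in $\KK^H$.

Put $M=\bigoplus_{n<\infty}M_n$. Let $\sigma\in\KK^G(M,M)$ and $\iota\in\KK^G(M,M_\infty)$ be given on the summand $M_n$ by the inclusions into $M_{n+1}$ and into $M_\infty$, respectively. Then $\iota\circ(1-\sigma)=0$. Over each finite cyclic subgroup we have $\sigma^2=0$, so $1-\sigma$ is invertible there. Theorem \ref{thm: BC} gives $\id_{C(Y)}\otimes\iota=0$. The inclusion $M_0\to M_\infty$ is the composition
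\[
M_0\to C(Y)\otimes M_0\to C(Y)\otimes M_\infty\to M_\infty,
\]
where the first map is $x\mapsto 1\otimes x$ and the last is multiplication. So it is zero in $\KK^G$.

It follows that $M_0\to J_0\to J_\infty$ and $\Sigma\widehat J_0\to\Sigma\widehat J_\infty\to M_\infty$ are zero in $\KK^G$. By exactness, $J_0\to J_\infty$ factors in $\KK^G$ through $J_0\to\widehat J_0$, and $\widehat J_0\to\widehat J_\infty$ factors through $J_\infty\to\widehat J_\infty$. By Lemma \ref{lem: functor}, a class in $\Kt_*(\Omega(J_0))$ that vanishes in $\Kt_*(\Omega(\widehat J_0))$ also vanishes in $\Kt_*(\Omega(J))$. Likewise, the image of $\Kt_*(\Omega(\widehat J_0))$ in $\Kt_*(\Omega(\widehat J))$ is contained in the image of $\Kt_*(\Omega(J))$. Since $\Omega(J)$ and $\Omega(\widehat J)$ are the directed unions of the algebras $\Omega(J_0)$ and $\Omega(\widehat J_0)$, the result follows.
\end{proof}

\begin{lemma}\label{lem: stable lifting}
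Let $I\subseteq\widehat I\subseteq L$ be C*-algebras such that $\Kt_*(I)\to\Kt_*(\widehat I)$ is an isomorphism. Let $p\in L$ be a projection and let $h\in L$ be self-adjoint, with
\[
p-h\in\widehat I,\qquad h-h^2\in I,\qquad hI\subseteq I,\qquad h\widehat I\subseteq\widehat I.
\]
Then there are $n\geq 1$ and a unitary $U\in 1+\M_{2n+1}(\widehat I)$ such that
\[
U\,\diag(p,1_n,0_n)\,U^*-\diag(h,1_n,0_n)\in\M_{2n+1}(I).
\]
\end{lemma}
\begin{proof}
Replacing $L$, $p$, $h$ by $L\oplus\C$, $(p,1)$, $(h,1)$, we may assume that $h\notin\widehat I$. Then $E=I+\C h+\C1$ and $\widehat E=\widehat I+\C p+\C1$ are C*-subalgebras of $\widetilde L$, and the inclusion $E\subseteq\widehat E$ induces $E/I\cong\widehat E/\widehat I\cong\C^2$. By the five lemma, $[p]$ lies in the image of $\Kt_0(E)\to\Kt_0(\widehat E)$. Hence, for large $n$, some unitary $U_0\in\M_{2n+1}(\widehat E)$ conjugates $\diag(p,1_n,0_n)$ into $\M_{2n+1}(E)$. The unitary group of $\M_{2n+1}(\C^2)$ is connected, so the image of $U_0$ there lifts to a unitary $U_1\in\M_{2n+1}(E)$. Take $U=U_1^*U_0$.
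\end{proof}

\subsection{A Rokhlin lemma}
Fix an amenable $G$-space $Y$, and put $X=Y\times[0,1]^G$. For a Borel set $Z\subseteq X$, let
\[
\size(Z)=\sup_{y\in Y}m(\{x\colon (y,x)\in Z\}).
\]
This quantity is subadditive and $G$-invariant. The first lemma uses the familiar coupling of probability measures by exponential clocks.

\begin{lemma}\label{lem: clocks}
Let $S\subseteq G$ be finite with $1\in S$, and let $\delta>0$. There are an open set $O\subseteq X$ with $\size(X\setminus O)<\delta$ and a locally constant map $c\colon O\to G$ with finite range, such that $c(sz)=sc(z)$ whenever $s\in S$ and $z,sz\in O$.
\end{lemma}
\begin{proof}
For a map $\nu$ as in the definition of amenability, put
\[
\nu^-_y(g)=\min_{s\in S}\nu_{sy}(sg),\qquad \nu^+_y(g)=\max_{s\in S}\nu_{sy}(sg).
\]
Choose $\nu$ so that $\sum_g\nu_y^-(g)>(1-\delta)\sum_g\nu_y^+(g)$ for all $y$. Let $F\subseteq G$ be a finite set supporting every $\nu_y^+$. The functions $\tau_g(x)=-\log x_g$ are independent exponential random variables with mean one. For $g\in F$, let $O_g$ be the open set of those $(y,x)$ such that $0<x_f<1$ for all $f\in F$, $\nu^-_y(g)>0$, and
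\[
\nu^+_y(f)\tau_g(x)<\nu^-_y(g)\tau_f(x)\qquad\text{for all } f\in F\setminus\{g\}.
\]
If $(y,x)\in O_g$ and $s\in S$, then $sg$ is the unique minimizer of $f\mapsto\tau_f(sx)/\nu_{sy}(f)$ on the support of $\nu_{sy}$. Consequently the sets $O_g$ are disjoint, and the map $c$ that equals $g$ on $O_g$ has the required equivariance on $O=\bigcup_gO_g$. When $\nu_y^-(g)>0$, the fibre of $O_g$ over $y$ has measure
\[
\frac{\nu_y^-(g)}{\nu_y^-(g)+\sum_{f\neq g}\nu_y^+(f)}\geq\frac{\nu^-_y(g)}{\sum_f\nu_y^+(f)}.
\]
Summing over $g$ and using compactness of $Y$, we get $\size(X\setminus O)<\delta$.
\end{proof}

In the next lemma, functions $X\to c_0(G)$ are also regarded as diagonal elements of $C(X)\otimes\K$.

\begin{lemma}\label{lem: tower}
Let $S\subseteq G$ be finite, let $\varepsilon>0$, and let $n\in\N$. There are continuous maps $\mu,\kappa,r_1,\ldots,r_n\colon X\to[0,1]^G$, all supported in a common finite subset of $G$, such that:
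\begin{itemize}
\item[(i)] each $\mu(z)$ is a probability measure, and for $s\in S$ and $z\in X$ we have
\[\|\mu(sz)-s\mu(z)\|_1\leq\varepsilon,\qquad\|\kappa(sz)-s\kappa(z)\|_\infty\leq\varepsilon;\]
\item[(ii)] if $\mu(z)$ is not a point mass, then $\kappa(z)=1$ on the support of $\mu(z)$;
\item[(iii)] $\mu r_i=r_i$ and $\kappa r_i=0$, and the elements $s\cdot r_i$, for $s\in S$ and $i\leq n$, are pairwise orthogonal;
\item[(iv)] $\sup_yd_y(\kappa)<\inf_yd_y(r_i)$ for all $i$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $1\in S=S^{-1}$. Choose $\nu$ as in the definition of amenability for $S$ and $\varepsilon/3$. Choose a finitely supported $\chi\colon G\to[0,1]$ that equals $1$ on the supports of all $\nu_y$ and satisfies $\|s\chi-\chi\|_\infty\leq\varepsilon/3$ for $s\in S$. (Such functions exist on any group.) The action on $[0,1]^G$ has infinitely many free orbits, so there are nonzero positive contractions $f_1,\ldots,f_n\in C([0,1]^G)$ whose translates $s\cdot f_i$, for $s\in S$ and $i\leq n$, are pairwise orthogonal. Fix $\delta>0$ with
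\begin{equation}\label{eq: delta}
(2+|\supp\chi|)\,\delta<\min_i m(\{f_i>0\}).
\end{equation}

Let $R\geq12/\varepsilon$ be an integer, and apply Lemma \ref{lem: clocks} with $\delta/|S^R|$ to obtain $O$ and $c$. The measures of the fibres of a closed set are upper semicontinuous in $y$. By compactness of $Y$, some closed neighbourhood $Z$ of $X\setminus O$ therefore has size less than $\delta/|S^R|$. Choose a continuous $u_0\colon X\to[0,1]$ that is $1$ off $O$ and $0$ off $Z$, and put
\[
u(z)=4\max_{0\leq j\leq R}\ \max_{g\in S^j}\ (1-j/R)\,u_0(gz).
\]
Then $u=4$ off $O$, $\size(\{u>0\})<\delta$, and $|u(sz)-u(z)|\leq\varepsilon/3$ for $s\in S$.

For $j=0,1,2,3$, put $b_j=\min(1,(u-j)_+)$. Let $e_j(z)$ be $1-b_j(z)$ times the point mass at $c(z)$ if $z\in O$, and let $e_j(z)=0$ otherwise. Since $1-b_j$ vanishes off $O$, the map $e_j$ is continuous and
\[
\|e_j(sz)-se_j(z)\|_1=|b_j(sz)-b_j(z)|\leq\varepsilon/3\qquad(s\in S).
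\]
For $z=(y,x)$, define
\[
\mu(z)=e_2(z)+b_2(z)\nu_y,\qquad\kappa(z)=b_1(z)\max(e_3(z),\chi),\qquad r_i(z)=f_i(x)e_0(z).
\]
Condition (i) follows from the estimates above. If $\mu(z)$ is not a point mass, then $b_2(z)>0$, so $b_1(z)=1$. If moreover $e_2(z)\neq0$, then $b_3(z)=0$. This gives (ii). Where $r_i\neq0$ we have $b_1=b_2=0$, which together with the choice of the $f_i$ gives (iii). Finally, $d_y(\kappa)\leq(1+|\supp\chi|)\delta$ and $d_y(r_i)\geq m(\{f_i>0\})-\delta$, so (iv) follows from \eqref{eq: delta}.
\end{proof}

\subsection{Approximately invariant vectors}

\begin{theorem}\label{thm: vector}
Let $E$ be a unital $G$-algebra, let $N\subseteq E\otimes\K$ be a locally inner inclusion with $1\otimes c_0(G)\subseteq N$, and let $D$ be a Bernoulli algebra. For all finite $S\subseteq G$ and $\varepsilon>0$, there is a unit vector $\xi\in(E\omax D)\otimes\ell^2(G)\otimes\HH$ such that
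\[
\max_{s\in S}\|s\cdot\xi-\xi\|<\varepsilon\qquad\text{and}\qquad\dist\big(\xi\xi^*,\,N\odot D\odot\K(\HH)\big)<\varepsilon.
\]
\end{theorem}
\begin{proof}
Let $Y$ and $\pi$ be as in Definition \ref{df: Bernoulli}; we omit $\pi$ from the notation. Put $\widehat N_D=(E\omax D)\otimes\K$, let $N_D$ be the closure of $N\odot D$ in it, and put
\[
L=(N_D)_\omega\subseteq\widehat L=(\widehat N_D)_\omega .
\]

\emph{Step 1: the tower.} Choose finite sets $S_n$ increasing to $G$. Apply Lemma \ref{lem: tower} to $S_n$, $1/n$ and $n$, to obtain $\mu_n$, $\kappa_n$ and $r_{n,i}$. These elements are diagonal, so they belong to $N_D$. The pointwise square root of $\mu_n$ is a unit vector $\eta_n\in D\otimes\ell^2(G)$, and $\|s\cdot\eta_n-\eta_n\|^2\leq1/n$ for $s\in S_n$. Thus
\[
p=(\eta_n\eta_n^*)_n\in\widehat L,\qquad h=(\mu_n)_n\in L,\qquad k=(\kappa_n)_n\in L
\]
are invariant. Moreover, $p$ is a projection and $h$ commutes with $k$. Define invariant subalgebras
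\[
\widehat J=\{x\in\widehat L\colon kx=x=xk\},\qquad J=\widehat J\cap L .
\]
Both are closed under multiplication by $h$ and by $C(Y)$. At points where $\mu_n$ is a point mass, $\eta_n\eta_n^*=\mu_n=\mu_n^2$. So part (ii) of Lemma \ref{lem: tower} gives
\begin{equation}\label{eq: remainder}
p-h\in\widehat J,\qquad h-h^2\in J.
\end{equation}

The inclusion $J\subseteq\widehat J$ is locally inner. To see this, take separable subsets of $J$ and $\widehat J$. They are represented by sequences in the closures of $N_0\odot D$ and $\widehat N_0\odot D$, for some separable subalgebras $N_0\subseteq N$ and $\widehat N_0\subseteq E\otimes\K$. We may assume that $1\otimes c_0(G)\subseteq N_0$. Given a finite cyclic subgroup $H$, let $z$ be the corresponding $H$-invariant multiplier of $E\otimes\K$. The constant sequence $z\otimes1_D$ commutes with $k$, so it is a multiplier of $\widehat J$, and it has the required properties.

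\emph{Step 2: copies of the remainder.} We claim that there are $t_{g,i}\in L$, for $(g,i)\in G\times\N$, such that
\begin{equation}\label{eq: copies}
s\cdot t_{g,i}=t_{sg,i},\qquad t_{g,i}^*t_{f,j}=\delta_{g,f}\delta_{i,j}\,k,\qquad ht_{g,i}=t_{g,i},\qquad kt_{g,i}=0 .
\end{equation}
By part (iv) of Lemma \ref{lem: tower} and \eqref{eq: comparison}, we have $\kappa_n\precsim r_{n,i}$ in $D\otimes\K$. Local innerness for the trivial subgroup gives a unitary multiplier of $E\otimes\K$ that commutes with $1\otimes c_0(G)$ and conjugates $1\otimes\K$ into $N$. Conjugating by it shows that $\kappa_n\precsim r_{n,i}$ in $N_D$. For $i\leq n$, choose $x_{n,i}\in N_D$ with $\|x_{n,i}^*r_{n,i}x_{n,i}-\kappa_n\|<1/n$. The sequence $(r_{n,i}^{1/2}x_{n,i})_{n\geq i}$ is bounded, so it defines an element $t_i\in L$. By part (iii) of Lemma \ref{lem: tower} and the invariance of $h$ and $k$, the elements $t_{g,i}=g\cdot t_i$ satisfy \eqref{eq: copies}.

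\emph{Step 3: a stable solution.} By amenability of $Y$, there are unit vectors $\zeta_l\in C(Y)\otimes\HH$ with $\|g\cdot\zeta_l-\zeta_l\|\to0$ for all $g$. Since $C(Y)$ acts centrally on $\widehat L$, we can define
\[
\bar p=(p\,\zeta_l\zeta_l^*)_l\in\Omega(\widehat L),\qquad\bar h=(h\,\zeta_l\zeta_l^*)_l\in\Omega(L),
\]
and $\bar p$ is a projection. Put $I=\Omega(J)$ and $\widehat I=\Omega(\widehat J)$. By \eqref{eq: remainder} and Proposition \ref{prop: K-iso}, Lemma \ref{lem: stable lifting} applies to $\bar p$ and $\bar h$. Identifying $\HH^n$ equivariantly with $\HH$, we may take $n=1$ in its conclusion. We obtain a unitary $U=1+w$, with $w\in\M_3(\widehat I)$, and an element $x\in\M_3(I)$, such that
\begin{equation}\label{eq: stable}
U\Pi U^*=\diag(\bar h,1,0)+x,\qquad\text{where }\Pi=\diag(\bar p,1,0).
\end{equation}

\emph{Step 4: removing the summand $1$.} Represent the nine entries of $w$ by sequences of finite matrices over $\widehat J$, with respect to the standard basis $(\epsilon_{g,i})$ of $\HH$. Choose finitely supported functions $\chi_l\colon G\times\N\to[0,1]$ that equal $1$ on the indices occurring in the $l$-th terms of these sequences, and such that $\|g\chi_l-\chi_l\|_\infty\to0$ for all $g$. Put
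\[
T_l=\sum_{(g,i)}\chi_l(g,i)\,t_{g,i}\,\zeta_l\epsilon_{g,i}^*\in L\otimes\K(\HH).
\]
By \eqref{eq: copies}, we have $T_l^*T_l=k\otimes\chi_l^2$ and
\[
\|g\cdot T_l-T_l\|\leq\|g\chi_l-\chi_l\|_\infty+\|g\cdot\zeta_l-\zeta_l\|.
\]
Hence $T=(T_l)_l$ belongs to $\Omega(L)$, and $T^*T$ is a unit for the entries of $w$. Also by \eqref{eq: copies}, we have $\bar hT=T$ and $\widehat I\,T=0$. It follows that $\bar pT=T$. Now let
\[
R=\begin{pmatrix}1&T&0\\0&0&1\end{pmatrix},\qquad\Pi_0=\diag(\bar p,0).
\]
Then $\Pi_0R=R\Pi$ and
\[
R^*R-1=\begin{pmatrix}0&T&0\\T^*&T^*T-1&0\\0&0&0\end{pmatrix}.
\]
Therefore $aR^*Rw=aw$ and $aR^*Rw^*=aw^*$ for every $a\in\M_3(\widehat I)$. These identities show that $W=1+RwR^*$ is unitary and that
\[
W\Pi_0W^*=\Pi_0+R(w\Pi+\Pi w^*+w\Pi w^*)R^*=\Pi_0+R(U\Pi U^*-\Pi)R^*.
\]
By \eqref{eq: stable}, we conclude that
\begin{equation}\label{eq: final}
W\Pi_0W^*=\diag(\bar h,0)+RxR^*\in\M_2(\Omega(L)).
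\end{equation}

Represent $W$ by unitaries $W_{l,n}$ in the unitization of $\widehat N_D\otimes\K(\HH\oplus\HH)$, and consider the unit vectors $\xi_{l,n}=W_{l,n}((\eta_n\otimes\zeta_l)\oplus0)$. The invariance of $W$ and \eqref{eq: final} give
\[
\lim_{l\to\omega}\lim_{n\to\omega}\|g\cdot\xi_{l,n}-\xi_{l,n}\|=0,\qquad
\lim_{l\to\omega}\lim_{n\to\omega}\dist\big(\xi_{l,n}\xi_{l,n}^*,N_D\otimes\K(\HH\oplus\HH)\big)=0.
\]
Since $\HH\oplus\HH\cong\HH$, one of these vectors is as required.
\end{proof}

\section{Classification of actions and equivariant *-homomorphisms}

We first show that equivariant *-homomorphisms extend uniquely along local equivalences. As in \cite{GS}, a Rokhlin-type assumption is needed only for the codomain.

\subsection{Equivariant *-homomorphisms}
In this subsection, $A\subseteq B$ is a unital inclusion of separable $G$-algebras that is a local equivalence. Applying Lemma \ref{lem: criterion} in each coordinate shows that $A_\omega\subseteq B_\omega$ is locally inner. In particular, there is a unitary $v\in B_\omega\cap A'$ with $vBv^*\subseteq A_\omega$. The unitaries $v_g=g\cdot v$ have the same two properties. So the *-homomorphisms
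\[
\psi_g\colon B\to A_\omega,\qquad\psi_g(b)=v_gbv_g^*,
\]
restrict to the identity on $A$, and satisfy $s\cdot\psi_g(b)=\psi_{sg}(s\cdot b)$. The diagonal matrix $V=\diag(v_g)_{g\in G}$ is an invariant unitary multiplier of $B_\omega\otimes\K$, and
\[
\Psi(b)=V(b\otimes1)V^*=\diag(\psi_g(b))_{g\in G}
\]
defines an equivariant *-homomorphism from $B$ to the multiplier algebra of $A_\omega\otimes\K$. Put $E_1=A_\omega\cap A'$ and $E_2=B_\omega\cap B'$, and define
\begin{align*}
N_1&=\{x\in E_1\otimes\K\colon x\Psi(b)=\Psi(b)x\text{ for all }b\in B\},\\
N_2&=\{x\in E_2\otimes\K\colon VxV^*\in A_\omega\otimes\K\}.
\end{align*}
These are invariant C*-subalgebras, and both contain $1\otimes c_0(G)$.

\begin{lemma}\label{lem: commutants}
The inclusions $N_1\subseteq E_1\otimes\K$ and $N_2\subseteq E_2\otimes\K$ are locally inner.
\end{lemma}
\begin{proof}
Fix a finite cyclic subgroup $H$. For $j=1,2$, let $x=(x_{g,f})$ range over a countable subset of $N_j$, and let $y$ range over a countable subset of $E_j$. It is enough to find unitaries $z_g\in E_j$, for $g\in G$, such that
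\[
s\cdot z_g=z_{sg}\quad(s\in H),\qquad z_gx_{g,f}=x_{g,f}z_f,\qquad z_gyz_f^*\otimes e_{g,f}\in N_j,
\]
where $e_{g,f}$ are the matrix units of $\K$. The required multiplier is then $\diag(z_g)_{g\in G}$.

Let $j=1$. The third condition says that $z_gyz_f^*\psi_f(b)=\psi_g(b)z_gyz_f^*$ for $b\in B$. By Lemma \ref{lem: saturation} (i), it suffices to find approximate solutions in $A_\omega$. Take a unitary $z\in B$ as in Lemma \ref{lem: criterion} for $H$, and put $z_g=\psi_g(z^*)$. These unitaries approximately commute with $A$ and approximately satisfy the first condition. They satisfy the second exactly, since $x$ commutes with $\Psi(z^*)$. If $zbz^*$ is close to $a\in A$, then
\[
\psi_g(z^*)\,y\,\psi_f(zb)\approx\psi_g(z^*)\,ya\,\psi_f(z)=\psi_g(z^*a)\,y\,\psi_f(z)\approx\psi_g(bz^*)\,y\,\psi_f(z).
\]
This is the third condition, up to a small error.

Let $j=2$. Since $A_\omega\subseteq B_\omega$ is locally inner, there is an $H$-invariant unitary $z\in B_\omega$ that commutes with all $\psi_g(B)$ and all $v_gx_{g,f}v_f^*$, and conjugates all $v_gyv_f^*$ into $A_\omega$. The unitaries $z_g=v_g^*zv_g$ commute with $B$ and satisfy the three conditions.
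\end{proof}

\begin{proposition}\label{prop: uniqueness}
Let $C$ be a unital separable $G$-algebra with the Bernoulli property. Let $\rho_1,\rho_2\colon B\to C_\omega$ be unital equivariant *-homomorphisms that agree on $A$. Then $\rho_1=\Ad(u)\circ\rho_2$ for some $G$-invariant unitary $u\in C_\omega$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem: saturation} (ii), there is a unital equivariant *-homomorphism from a Bernoulli algebra $D$ into $C_\omega$ whose range commutes with $\rho_1(B)$ and $\rho_2(B)$. Together with the ultrapower of $\rho_i$, it induces an equivariant *-homomorphism
\[
\Lambda_i\colon B_\omega\omax D\to(C_\omega)_\omega .
\]
The maps $\Lambda_1$ and $\Lambda_2$ agree on $A_\omega\odot D$.

Let $S\subseteq G$ be finite and let $\varepsilon>0$. Let $\xi$ be given by Theorem \ref{thm: vector} for $N_2\subseteq E_2\otimes\K$, and regard its entries as elements of $B_\omega\omax D$. They commute with $B$, so
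\[
(V\xi)\,b\,(V\xi)^*=\Psi(b)\,V\xi\xi^*V^*\qquad(b\in B).
\]
By the definition of $N_2$, this element is at distance at most $\varepsilon\|b\|$ from $A_\omega\odot D\odot\K\odot\K(\HH)$. Let $\xi_i$ be the unit vector obtained by applying $\Lambda_i$ to the entries of $V\xi$. Then
\[
\|\xi_1\rho_1(b)\xi_1^*-\xi_2\rho_2(b)\xi_2^*\|\leq2\varepsilon\|b\|\qquad(b\in B).
\]
Put $u=\xi_1^*\xi_2\in(C_\omega)_\omega$. Multiplying by $\xi_1^*$ on the left and by $\xi_2$ on the right gives $\|\rho_1(b)u-u\rho_2(b)\|\leq2\varepsilon\|b\|$. The case $b=1$ of the displayed inequality shows that $u^*u$ and $uu^*$ are within $2\varepsilon$ of $1$. Since $V$ is invariant, we also have $\|s\cdot u-u\|\leq2\varepsilon$ for $s\in S$. The result now follows from Lemma \ref{lem: saturation} (i).
\end{proof}

\begin{proposition}\label{prop: existence}
Let $C$ be a unital separable $G$-algebra with the Bernoulli property. Every unital equivariant *-homomorphism $\rho\colon A\to C_\omega$ extends to an equivariant *-homomorphism $B\to C_\omega$.
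\end{proposition}
\begin{proof}
As in the previous proof, $\rho$ induces an equivariant *-homomorphism $\Lambda\colon A_\omega\omax D\to(C_\omega)_\omega$ for some Bernoulli algebra $D$. Given $S$ and $\varepsilon$, let $\xi$ be given by Theorem \ref{thm: vector} for $N_1\subseteq E_1\otimes\K$. Define a unital completely positive map by
\[
\theta(b)=\Lambda(\xi^*\Psi(b)\xi)\qquad(b\in B).
\]
The entries of $\xi$ commute with $A$, and $\Psi(a)=a\otimes1$ for $a\in A$. So $\theta$ extends $\rho$. By the definition of $N_1$, we have $\|[\xi\xi^*,\Psi(b)]\|\leq2\varepsilon\|b\|$. Hence
\[
\|\theta(bb')-\theta(b)\theta(b')\|\leq2\varepsilon\|b\|\|b'\|\qquad(b,b'\in B).
\]
Since $\Psi$ is equivariant, $\|s\cdot\theta(b)-\theta(s\cdot b)\|\leq2\varepsilon\|b\|$ for $s\in S$. Now apply Lemma \ref{lem: saturation} (i), with one unknown for each element of a countable dense invariant $\mathbb Q[i]$-*-subalgebra of $B$ whose intersection with $A$ is dense in $A$.
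\end{proof}

\subsection{Reduction to finite cyclic subgroups}

\begin{theorem}\label{thm: main}
Let $G$ be a countable exact group, and let $\alpha$ and $\beta$ be actions of $G$ with the Bernoulli property on unital separable C*-algebras $A$ and $B$. A unital cocycle morphism $(A,\alpha)\to(B,\beta)$ is approximately unitarily equivalent to a cocycle conjugacy if and only if it is so over every finite cyclic subgroup of $G$.
\end{theorem}
\begin{proof}
The forward implication is trivial. For the converse, note that a cocycle perturbation of $\beta$ does not change the action on $B_\omega\cap B'$. So we may assume that the morphism is an inclusion $A\subseteq B$. Proposition \ref{prop: existence}, with $C=A$, gives an equivariant *-homomorphism $\rho\colon B\to A_\omega$ that is the identity on $A$. Apply Proposition \ref{prop: uniqueness}, with $C=B$, to $\rho$ and the canonical embedding $B\to B_\omega$. We obtain a $G$-invariant unitary $u\in B_\omega$ with $\rho(b)=ubu^*$ for $b\in B$. Thus $u$ commutes with $A$, and $uBu^*\subseteq A_\omega$. A sequence of unitaries representing $u$ shows that the condition of Lemma \ref{lem: criterion} holds with $H=G$.
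\end{proof}

The next version makes no assumption on the actions, and does not require units.

\begin{theorem}\label{thm: nonunital}
Let $G$ be a countable exact group, and let $\phi\colon(A,\alpha)\to(B,\beta)$ be an equivariant *-homomorphism between separable $G$-algebras. If $\widetilde\phi\colon\widetilde A\to\widetilde B$ is a local equivalence, then $\alpha\otimes\delta^G\simeq\beta\otimes\delta^G$.
\end{theorem}
\begin{proof}
The map $\widetilde\phi\otimes\id_\DD$ is a local equivalence between actions with the Bernoulli property. By Theorem \ref{thm: main}, it is approximately unitarily equivalent to a cocycle conjugacy $(\theta,u)$. Let $q_A\colon\widetilde A\otimes\DD\to\DD$ and $q_B\colon\widetilde B\otimes\DD\to\DD$ be the quotient maps. Then $q_B\circ\theta$ is approximately unitarily equivalent to $q_A$, so these two maps have the same kernel. Hence $\theta(A\otimes\DD)=B\otimes\DD$.
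\end{proof}

\begin{remark}\label{rem: sharp}
The Bernoulli property cannot be omitted from Theorem \ref{thm: main}. If $G$ is nontrivial, torsion-free and amenable, then the first factor embedding $(\JS,\id)\to(\JS\otimes\JS,\id\otimes\delta^G)$ is a local equivalence from a trivial action to an outer one. Nor can the given morphism be replaced by the pointwise condition of \cite{Iz} and \cite{GS}. All automorphisms of a UHF-algebra are approximately inner, but some UHF-algebras have strongly outer actions of $\Z^2$ that are not cocycle conjugate \cite{KM}. These actions have the Bernoulli property by Proposition \ref{prop: automatic}.
\end{remark}

\subsection{Applications}
The Baum-Connes conjecture allows one to test on finite subgroups whether an equivariant map induces an isomorphism on the K-theory of crossed products. In our setting the conclusion holds for the crossed products themselves.

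\begin{corollary}
Let $\phi\colon(A,\alpha)\to(B,\beta)$ be a unital equivariant *-homomorphism between actions with the Bernoulli property. If $\phi$ is a local equivalence, then $\phi\rtimes G\colon A\rtimes_\alpha G\to B\rtimes_\beta G$ is approximately unitarily equivalent to an isomorphism. In particular, it induces an isomorphism of Cuntz semigroups.
\end{corollary}
\begin{proof}
Let $w_n\in B$ be unitaries implementing the equivalence of $\phi$ with a cocycle conjugacy $(\theta,u)$. Let $\lambda_g$ denote the canonical unitaries. Then $\Ad(w_n)\circ(\phi\rtimes G)$ converges pointwise to the isomorphism $a\lambda_g\mapsto\theta(a)u_g\lambda_g$.
\end{proof}

Call an action \emph{locally Rokhlin} if its restriction to every nontrivial finite cyclic subgroup has the Rokhlin property, in the sense used in \cite{GS}. Every action of a torsion-free group is locally Rokhlin. The results of \cite{GS} provide the hypothesis of our theorems for such actions.

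\begin{lemma}\label{lem: Rokhlin}
Let $\phi\colon(A,\alpha)\to(B,\beta)$ be an equivariant *-homomorphism between locally Rokhlin actions on separable C*-algebras. Suppose that $\phi$ is approximately unitarily equivalent, with unitaries in $\widetilde B$, to an isomorphism $\theta\colon A\to B$. Then $\widetilde\phi$ is a local equivalence, and so is $\phi$ if the algebras are unital.
\end{lemma}
\begin{proof}
For the trivial subgroup this is the hypothesis. Let $H$ be a nontrivial finite cyclic subgroup. The actions $\alpha|_H$ and $\theta^{-1}\circ\beta|_H\circ\theta$ have the Rokhlin property and are pointwise approximately unitarily equivalent. By \cite[Theorem 3.4]{GS}, they are conjugate by an approximately inner automorphism. So we may assume that $\theta$ is $H$-equivariant. By \cite[Proposition 3.1]{GS}, the approximate unitary equivalence of $\phi$ and $\theta$ can then be implemented by $H$-invariant unitaries.
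\end{proof}

Any classification of *-homomorphisms can now be used. We state the result for the class considered in \cite{GS}, whose members need not be simple.

\begin{corollary}
Let $G$ be a countable exact group. Let $A$ and $B$ be sequential inductive limits of 1-dimensional NCCW-complexes with trivial $\Kt_1$-groups, with strictly positive elements $s_A$ and $s_B$. Let $\alpha$ and $\beta$ be locally Rokhlin actions on $A$ and $B$ (arbitrary actions, if $G$ is torsion-free). Suppose that there is an equivariant *-homomorphism $\phi\colon A\to B$ such that $\Cu^\sim(\phi)$ is an isomorphism sending $[s_A]$ to $[s_B]$. Then $\alpha\otimes\delta^G\simeq\beta\otimes\delta^G$.
\end{corollary}
\begin{proof}
By Robert's classification \cite{Rob}, the map $\Cu^\sim(\phi)$ is induced by an isomorphism, and this isomorphism is approximately unitarily equivalent to $\phi$. Apply Lemma \ref{lem: Rokhlin} and Theorem \ref{thm: nonunital}.
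\end{proof}

\section{Equivariant absorption}

In this section $G$ is a countable exact group. We apply Theorem \ref{thm: main} to first factor embeddings.

\subsection{Absorption of strongly self-absorbing actions}
Following \cite{Sz1,Sz4}, an action $\sigma$ of a group $H$ on a unital separable C*-algebra $E$ is called \emph{strongly self-absorbing} if the first factor embedding $E\to E\otimes E$ is an $H$-equivalence. For the trivial group and $E\neq\C$, this is the notion of a strongly self-absorbing C*-algebra from \cite{TW}.

\begin{theorem}\label{thm: absorption}
Let $\alpha$ be an action of $G$ with the Bernoulli property on a unital separable C*-algebra $A$. Let $\sigma$ be an action of $G$ on a unital separable C*-algebra $E$ whose restrictions to finite cyclic subgroups are strongly self-absorbing. The following are equivalent:
\begin{itemize}
\item[(i)] $\alpha\simeq\alpha\otimes\sigma$;
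\item[(ii)] $\alpha|_H\simeq\alpha|_H\otimes\sigma|_H$ for every finite cyclic subgroup $H$.
\end{itemize}
\end{theorem}
\begin{proof}
Only the implication from (ii) to (i) needs proof. Let $H$ be finite cyclic. The embedding $x\mapsto x\otimes1$ of $A\otimes E$ into $(A\otimes E)\otimes E$ is an $H$-equivalence, by the assumption on $\sigma$. This remains true if the actions are perturbed by a cocycle in $A\otimes E$, since the unitaries in Lemma \ref{lem: criterion} can be chosen to approximately commute with the cocycle. By (ii), it follows that $A\to A\otimes E$ is an $H$-equivalence. Both $\alpha$ and $\alpha\otimes\sigma$ have the Bernoulli property, so Theorem \ref{thm: main} gives (i).
\end{proof}

For UHF-algebras of infinite type, the next result is a counterpart of \cite[Theorem 5.2]{GS} for infinite groups.

\begin{corollary}
Let $E$ be a strongly self-absorbing C*-algebra, and let $A$ be a unital separable C*-algebra with $A\cong A\otimes E$. Let $\alpha$ be an action of $G$ on $A$ with the Bernoulli property. Suppose that $G$ is torsion-free or, more generally, that $\alpha$ is locally Rokhlin. Then $\alpha\simeq\alpha\otimes\sigma$ for every action $\sigma$ of $G$ on $E$. In particular, $A\rtimes_\alpha G$ absorbs $E$.
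\end{corollary}
\begin{proof}
The embedding $A\to A\otimes E$ is approximately unitarily equivalent to an isomorphism \cite{TW}, and $\alpha\otimes\sigma$ is locally Rokhlin. Apply Lemma \ref{lem: Rokhlin} and Theorem \ref{thm: main}. For the last statement, take $\sigma$ to be trivial.
\end{proof}

\subsection{Classification of strongly self-absorbing actions}

\begin{theorem}\label{thm: ssa}
Let $\sigma$ and $\sigma'$ be actions of $G$ with the Bernoulli property on unital separable C*-algebras.
\begin{itemize}
\item[(i)] The action $\sigma$ is strongly self-absorbing if and only if $\sigma|_H$ is strongly self-absorbing for every finite cyclic subgroup $H$.
\item[(ii)] If $\sigma$ and $\sigma'$ are strongly self-absorbing, then $\sigma\simeq\sigma'$ if and only if $\sigma|_H\simeq\sigma'|_H$ for every finite cyclic subgroup $H$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is Theorem \ref{thm: main} for the first factor embedding. For (ii), suppose that the restrictions are cocycle conjugate. Then $\sigma|_H\simeq\sigma|_H\otimes\sigma|_H\simeq\sigma|_H\otimes\sigma'|_H$ for every finite cyclic $H$. By Theorem \ref{thm: absorption}, $\sigma\simeq\sigma\otimes\sigma'$. By symmetry, $\sigma'\simeq\sigma\otimes\sigma'$.
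\end{proof}

\begin{remark}
A strongly self-absorbing C*-algebra is simple, nuclear and $\JS$-stable, and it is either purely infinite or stably finite with a unique trace \cite{TW,Win}. If $G$ is amenable, Proposition \ref{prop: automatic} therefore shows that Theorem \ref{thm: ssa} applies to all strongly outer actions on such algebras. If $G$ is also torsion-free, it follows that any two strongly outer actions on a given strongly self-absorbing C*-algebra are cocycle conjugate. This is the conjecture from \cite{Sz2}, proved in \cite{GaSz} in the purely infinite case and in \cite[Corollary C]{Gar} in the finite case. In the finite case the present proof only needs the direct argument in Proposition \ref{prop: automatic} (i), so it does not depend on the classification theorems of those papers.
\end{remark}

\end{document}
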